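\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\conv}{\operatorname{conv}}
\newcommand{\xc}{\operatorname{xc}}
\newcommand{\ocp}{\operatorname{ocp}}
\newcommand{\STAB}{\operatorname{STAB}}
\newcommand{\ins}{\operatorname{ins}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Extended Formulations for Stable Set Polytopes of\\ Graphs Excluding a Planar Odd Minor}
\author{Claude}
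\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a fixed planar graph. For every graph that does not contain $H$ as an odd minor, we construct a polynomial-size extended formulation of the stable set polytope. This covers the graphs without $k$ disjoint odd cycles for every fixed $k$; the case $k=2$ is due to Conforti, Fiorini, Huynh and Weltge. It also determines exactly which odd-minor-closed classes admit such formulations. The construction runs in polynomial time, which proves a conjecture of Fiorini, Kober and McFarland on the maximum weight stable set problem.
\end{abstract}

\section{Introduction}

Let $G$ be a graph with edge-node incidence matrix $M$. Its \emph{stable set polytope} is
\[
\STAB(G)=\conv\{x\in\{0,1\}^{V(G)}\mid Mx\le\one\}.
\]
If $G$ is bipartite, the edge constraints and the variable bounds describe this polytope. We ask how rich the odd cycles of $G$ can be before every linear description becomes large, even with auxiliary variables. An \emph{extended formulation} of a polytope $P$ is a linear system whose solution set projects onto $P$. Its \emph{size} is its number of inequalities, and $\xc(P)$ denotes the smallest possible size.

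Write $\ocp(G)$ for the maximum number of node-disjoint odd cycles in $G$. Conforti, Fiorini, Huynh and Weltge~\cite{CFHW} proved that $\xc(\STAB(G))=O(n^2)$ for $n$-node graphs with $\ocp(G)\le1$. Together with Joret~\cite{CFHJW}, they obtained a polynomial bound when both $\ocp(G)$ and the genus are bounded. To our knowledge, no polynomial bound was known for all graphs with $\ocp(G)\le 2$.

Later progress has been algorithmic. Fiorini, Joret, Weltge and Yuditsky~\cite{FJWY} solved the maximum weight stable set problem in polynomial time when $\ocp(G)$ is bounded. Choi, Gorsky, Kim, McFarland and Wiederrecht~\cite{CGKMW} extended this to graphs of bounded odd-cycle-packing-treewidth. Very recently, Fiorini, Kober and McFarland~\cite{FKM} treated graphs embedded in a fixed surface with a bounded number of disjoint odd faces.

Each of these classes excludes some planar graph as an odd minor, as does the class studied earlier by Gerards~\cite{Gerards}. Here $H$ is an \emph{odd minor} of $G$ if there are disjoint trees $T_u\subseteq G$ for $u\in V(H)$, each with a proper colouring by the colours $0$ and $1$, such that for every $uv\in E(H)$ some monochromatic edge joins $T_u$ and $T_v$. It is conjectured in~\cite{FKM} that excluding a planar odd minor always makes the stable set problem tractable. Our main result proves this conjecture and its polyhedral counterpart.

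\begin{theorem}\label{thm:main}
For every planar graph $H$ there is a constant $d$ such that, for every $n$-node graph $G$ without $H$ as an odd minor, $\STAB(G)$ has an extended formulation of size $O(n^d)$. For fixed $H$, such a formulation can be computed from $G$ in polynomial time.
\end{theorem}

Taking for $H$ the disjoint union of $k+1$ triangles, we obtain the following.

\begin{corollary}\label{cor:ocp}
For every fixed $k$, the stable set polytopes of graphs $G$ with $\ocp(G)\le k$ have polynomial-size extended formulations.
\end{corollary}

Note that an efficient algorithm does not by itself give a small formulation, even for integer programs with bounded subdeterminants~\cite{CWZ}. The hypothesis of Theorem~\ref{thm:main} cannot be weakened: on planar graphs, stable set polytopes have superpolynomial extension complexity~\cite{AT} and the stable set problem is NP-hard~\cite{GJ}. Hence we get a dichotomy.

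\begin{corollary}\label{cor:dichotomy}
Let $\mathcal G$ be a class of graphs closed under odd minors. The stable set polytopes of the graphs in $\mathcal G$ have polynomial-size extended formulations if and only if some planar graph is not in $\mathcal G$. In that case the maximum weight stable set problem on $\mathcal G$ is solvable in polynomial time, and otherwise it is NP-hard.
\end{corollary}

The exponent $d$ depends on constants from graph minor theory, and we do not estimate it. For $\ocp(G)\le 1$, a short separate argument sharpens the quadratic bound of~\cite{CFHW}.

\begin{proposition}\label{prop:ocp1}
If $G$ has $n$ nodes and $\ocp(G)\le1$, then $\xc(\STAB(G))=O(|E(G)|+n^{3/2})$.
\end{proposition}

The proof of Theorem~\ref{thm:main} has a polyhedral part and a structural part. As in~\cite{CFHJW,CFHW}, we represent a stable set by its slack vector $\one-Mx$. We assemble this vector from pieces and remember only the class of each partial sum modulo the lattice $M\Z^{V(G)}$. For a graph drawn with even faces and a bounded number of \emph{arbitrary} vortices, a suitable order of summation visits only polynomially many classes. Tracking such classes goes back to the use of homology in~\cite{CFHJW,MSW}, and the curves that guide our order are related to the sketches of~\cite{FJWY}, where the vortices are bipartite. The passage from a dynamic program to a linear system follows Martin, Rardin and Campbell~\cite{MRC}.

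The structural part reduces the general case to this one. It rests on theorems of Robertson and Seymour~\cite{RS12,RS16} and of Geelen, Gerards, Reed, Seymour and Vetta~\cite{GGRSV}. Its guiding idea, that marked points of a surface either support a large grid or can be swept into a few vortices, is known from~\cite{Dvorak,DT,GPW,LT}. We prove a version that preserves the parities of the faces.

\paragraph{Outline} Section~\ref{sec:structure} locates the odd parts of a graph that excludes a planar odd minor. Section~\ref{sec:even} gives the formulation in the even-faced case. Section~\ref{sec:general} derives Theorem~\ref{thm:main} from a reduction to that case, which is proved in Section~\ref{sec:enlarge}. Section~\ref{sec:ocp1} proves Proposition~\ref{prop:ocp1}.

\section{The structure of graphs excluding a planar odd minor}\label{sec:structure}

We speak of \emph{nodes} in the graphs whose stable sets we study, and of \emph{vertices} in auxiliary graphs. Surfaces are compact, connected and without boundary, and genus means Euler genus. The \emph{adhesion} of a path decomposition is the largest intersection size of two consecutive bags. We use three standard facts.
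\begin{enumerate}[(S1)]
\item Let a connected graph be embedded in a surface of genus $g$. Gluing a disk to each facial walk (\emph{capping}) gives a cellular embedding of genus at most $g$. By Euler's formula, any $k$ faces of the given embedding have at most $k+g$ facial walks in total.
\item The treewidth of a connected graph is bounded in terms of its genus and diameter~\cite{Epp00}.
\item For all $g$ and $k$ there is $t$ such that every embedding of the $t\times t$ grid in a surface of genus at most $g$ has a $k\times k$ subgrid lying in a closed disk bounded by its outer cycle~\cite{GRS}.
\end{enumerate}

\begin{definition}
An \emph{$a$-near-embedding} of a graph $G$ consists of a surface of genus at most $a$, a set of nodes called \emph{pins} placed at distinct points of the surface, and edge-disjoint subgraphs called \emph{cells} whose union is $G$, subject to the following.
\begin{itemize}
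\item Each cell has a closed disk. The pins of the cell are exactly the pins in the disk, and they lie on its boundary. Distinct cells, and their disks, meet only in pins.
\item At most $a$ cells are designated as \emph{vortices}. The other cells are \emph{flaps} and have at most three pins each.
\item Each vortex has a path decomposition of adhesion at most $a$. Its pins, in their order around the disk, are assigned to distinct bags containing them, in the order of the bags.
\end{itemize}
\end{definition}

A near-embedding restricts to every subgraph, after shrinking the disks slightly. For tangles we follow~\cite{RS16}: if a separation $(G_0,G_1)$ belongs to a tangle $\cT$, then $G_0$ is the side that $\cT$ points away from. The tangle \emph{controls} a $K_t$ minor if no branch set lies in $G_0$ for any $(G_0,G_1)\in\cT$ of order less than $t$.

\begin{theorem}[{Robertson and Seymour~\cite[(3.1)]{RS16}, \cite[(8.1)]{RS9}}]\label{thm:RS}
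For every $t$ there are $a\ge1$ and $\theta_0>3a+1$ with the following property. Suppose that a tangle $\cT$ of order at least $\theta_0$ in $G$ controls no $K_t$ minor. Then there are a set $A$ of at most $a$ nodes and an $a$-near-embedding of $G-A$ such that no cell contains $G_1-A$ for any $(G_0,G_1)\in\cT$ of order at most $3a+1$ with $A\subseteq V(G_0)\cap V(G_1)$.
\end{theorem}

\begin{theorem}[Geelen et al.~\cite{GGRSV}]\label{thm:GGRSV}
For every $\ell$ there is $t>8\ell$ with the following property. If $G$ has no odd $K_\ell$ minor, then for every $K_t$ minor of $G$ there is a set $A$ of fewer than $8\ell$ nodes such that some bipartite block of $G-A$ meets all branch sets disjoint from $A$.
\end{theorem}

Fix a planar graph $H$, and let $n$ be the number of nodes of the input graph. A graph or node set is \emph{large} if it has more than $2n/3$ nodes, and \emph{small} if it has fewer than $n/3$. A graph is \emph{$\theta$-inseparable} if deleting at most $\theta$ nodes always leaves a large component.

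\begin{lemma}\label{lem:start}
There are $a$ and $\theta$, depending only on $H$, such that every $\theta$-inseparable $n$-node graph $G$ without $H$ as an odd minor has a set $A$ of at most $a$ nodes for which
\begin{enumerate}[(i)]
\item every non-bipartite block of $G-A$ is small, or
\item $G-A$ has an $a$-near-embedding in which all flaps and bags are small.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $t$ from Theorem~\ref{thm:GGRSV} for $\ell=|V(H)|$, and let $\theta\ge\max\{t,\theta_0\}$. Orient each separation of order less than $\theta$ towards the large component left by its separator. Any three large sets have a common node, so this is a tangle $\cT$.

Suppose that $\cT$ controls a $K_t$ minor. Let $A$ and the bipartite block $U$ be given by Theorem~\ref{thm:GGRSV}. Any other block $U'$ of $G-A$ is separated from $U$ by $A$ and at most one more node. Some branch set avoids this separator. It meets $U$ and lies in the large component. Thus $U'$ misses the large component, and (i) holds.

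Otherwise apply Theorem~\ref{thm:RS}. A flap is separated from the rest of $G$ by $A$ and its pins. A bag is separated by $A$, its assigned pin, and its intersections with the neighbouring bags. These separators have at most $3a+1$ nodes. Hence the large component lies outside the flap or bag, and (ii) holds. Finally, increase $a$ to at least $8\ell$.
\end{proof}

Call a graph $B$ \emph{admissible} if it is $2$-connected and large, has at most $n$ nodes, excludes $H$ as an odd minor, and comes with an $a$-near-embedding whose flaps and bags are small. By $2$-connectivity, a component of a flap that has an edge has at least two pins. We remove isolated nodes from flaps and discard empty cells. Then every flap is connected and has two or three pins.

\begin{definition}
The \emph{skeleton} $\Gamma_0$ of an admissible graph $B$ has as vertices the pins, the flaps, the bags, and one \emph{hub} for each vortex. Each flap is adjacent to its pins. Each bag is adjacent to its assigned pin (if any), its neighbouring bags, and its hub. We draw $\Gamma_0$ inside the disks and cap its facial walks. The graph $\Gamma$ is obtained by adding a vertex in each face and joining it to every corner of that face.
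\end{definition}

For a pin, flap or bag $\gamma$, let $B_\gamma$ be its set of nodes. For all other vertices of $\Gamma$ let $B_\gamma:=\emptyset$. For each node $v$, the vertices $\gamma$ with $v\in B_\gamma$ induce a connected subgraph $\Gamma_v$ of $\Gamma_0$, and each edge of $B$ lies in a flap or bag. So a $u$--$v$ path $P$ of $B$ can be followed by a walk in $\Gamma_0$, from any vertex of $\Gamma_u$ to any vertex of $\Gamma_v$, in which consecutive sets $B_\gamma$ share a node of $P$ and whose flaps and bags cover the edges of $P$. We call such a walk a \emph{trace} of $P$. In particular $\Gamma_0$ is connected, and $\Gamma$ is a \emph{triangulation}: a loopless, cellularly embedded multigraph whose facial walks have length three.

Let $\partial\gamma$ be the set of nodes of $B_\gamma$ that also lie in another set $B_{\gamma'}$. Then $|\partial\gamma|\le2a+1$. Put $\partial Y:=\bigcup_{\gamma\in Y}\partial\gamma$. Each node $v$ contributes weight $1/n$ to one vertex of $\Gamma_v$. A subgraph is \emph{heavy} if its weight exceeds $2/3$.

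\begin{lemma}\label{lem:transfer}
Let $Y\subseteq V(\Gamma)$ and suppose that $B-\partial Y$ has a large component $L$. Then $\Gamma-Y$ has a heavy component, which contains every $\gamma$ such that $B_\gamma$ meets $L$.
\end{lemma}

\begin{proof}
The nodes of $B_\gamma\setminus\partial\gamma$ have all their neighbours in $B_\gamma$. If $L$ met $B_\gamma$ for some $\gamma\in Y$, it would thus be contained in $B_\gamma$, which is not large. So $\bigcup_{v\in V(L)}\Gamma_v$ avoids $Y$. It is connected and heavy.
\end{proof}

Consider a facial walk of $\Gamma_0$ that visits only pins and bipartite flaps. Replace each passage $u,W,v$ through a flap by a $u$--$v$ path in $W$. We call the face \emph{odd} or \emph{even} according to the parity of the resulting closed walk, which does not depend on the chosen paths. Let $R\subseteq V(\Gamma)$ consist of the non-bipartite flaps and the vertices added in odd faces.

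We say that $Z\subseteq V(\Gamma)$ \emph{$c$-shields} a vertex $\gamma$ if there is a set $Y_\gamma$ of at most $c$ vertices, each within distance $c$ of $Z$, such that $\gamma$ is not in a heavy component of $\Gamma-Y_\gamma$. Our structural result is the following.

\begin{theorem}\label{thm:structure}
There is $c\ge1$, depending only on $H$ and $a$, such that if $B$ is admissible and $(2a+1)c$-inseparable, then some set of at most $c$ vertices of $\Gamma$ $c$-shields all vertices of $R$.
\end{theorem}

A minor is \emph{$R$-rooted} if each of its branch sets meets $R$. In view of Lemma~\ref{lem:transfer}, Theorem~\ref{thm:structure} is immediate from the next two lemmas.

\begin{lemma}\label{lem:nogrid}
There is $t$, depending only on $H$ and $a$, such that for admissible $B$ the graph $\Gamma$ has no $R$-rooted $t\times t$ grid minor.
\end{lemma}

\begin{lemma}\label{lem:shield}
For all $g$ and $t$ there is $c$ with the following property. Let $\Gamma$ be any triangulation of genus at most $g$ with nonnegative vertex weights of sum at most $1$, such that deleting at most $c$ vertices always leaves a heavy component. If $R\subseteq V(\Gamma)$ and $\Gamma$ has no $R$-rooted $t\times t$ grid minor, then some set of at most $c$ vertices $c$-shields all vertices of $R$.
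\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:nogrid}]
Suppose that there is such a minor with $t$ sufficiently large. Contract a spanning tree of each branch set. There are at most $a$ hubs, so by (S3) we find a $k\times k$ subgrid, with $k$ as large as we wish, in a disk that contains no image of a hub. Identify the disk with $[1,k]^2$ so that the grid is drawn in the standard way. A vertex of $\Gamma$ whose image lies in the disk thereby gets a \emph{position}. We measure distances between positions in the maximum norm. If a vertex is positioned in the interior of the square, its neighbours are positioned within distance $1$ of it. We work far from the boundary, where consequently no bags occur.

For a connected subgraph $Q$ of the grid, let its \emph{shadow} $\sh(Q)\subseteq B$ be the union of the flaps that belong to a branch set of $Q$ or are adjacent to one in $\Gamma$. The flaps around a pin or a face have connected union, and adjacent vertices of $\Gamma$ have a common flap in their closed neighbourhoods. So $\sh(Q)$ is connected. Every branch set meets $R$, so even the shadow of a single grid point contains an odd cycle. Subgraphs at distance at least $5$ have disjoint shadows.

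Represent $H$ as a minor of a grid and scale this picture by $200$. For $e=uv\in E(H)$, let $p_e$ be the midpoint of the segment representing $e$. Extend the trees representing $u$ and $v$ along this segment until they are at distance $10$ from $p_e$. Call the resulting trees $Q_u$, for $u\in V(H)$. Their shadows $F_u:=\sh(Q_u)$ are pairwise disjoint. Let $L_e$ be the union of the flaps positioned within distance $30$ of $p_e$. The graphs $L_e$ are pairwise disjoint, and $L_{uv}$ meets $F_w$ only for $w\in\{u,v\}$.

Fix $e=uv$ and an odd cycle $C\subseteq\sh(p_e)$, which is disjoint from $F_u\cup F_v$. We claim that $L_e$ has two disjoint paths from $C$, one to $F_u$ and one to $F_v$. In $L_e$, identify the nodes of $F_u$ into one node and those of $F_v$ into another. If the claim fails, then by Menger's theorem a single node $z$ meets all paths from $C$ to these two nodes. The shadow of the segment from $p_e$ to $Q_v$ joins $C$ to $F_v$ and avoids $F_u$. By symmetry, $z$ is neither of the identified nodes.

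The grid cycles formed by the points at distance $15$ and $25$ from $p_e$ have disjoint shadows. Both shadows lie in $L_e$ and meet $F_u$. Let $O$ be one of these cycles with $z\notin\sh(O)$. Since $B-z$ is connected, it contains a shortest path $P$ from $C-z$ to $\sh(O)$. Take a trace of $P$ minus its last node, starting at a flap of $\sh(p_e)$ and ending at a flap or bag containing the last edge of $P$. Every set $B_\gamma$ on this trace has a node outside $\sh(O)$. So the trace avoids the branch sets of $O$, and therefore stays inside $O$. Hence $P\subseteq L_e$. Continuing along $\sh(O)$, we reach $F_u$ without using $z$. This proves the claim.

The two paths and the two arcs of $C$ between them give two $F_u$--$F_v$ paths in $L_e$ with the same ends and different parities. Properly $2$-colour a spanning tree of each $F_u$. For each $e=uv$, extend the tree of $u$ by the interior of one of these two paths, chosen so that its last edge becomes monochromatic. Thus $H$ is an odd minor of $B$, a contradiction.
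\end{proof}

For Lemma~\ref{lem:shield} we need some notions from~\cite{RS12}. Let $\cT$ be a tangle of order $\theta$ in a cellularly embedded graph $\Gamma$. It is \emph{respectful} if every simple closed curve $F$ that meets $\Gamma$ only in vertices, and in fewer than $\theta$ of them, bounds a closed disk $\ins(F)$ that $\cT$ points away from. The \emph{radial graph} has a vertex for each vertex and each face of $\Gamma$, and an edge for each corner; it is drawn in the same surface. A \emph{short walk} is a closed walk $\Omega$ in the radial graph of positive length less than $2\theta$. We write $\ins(\Omega)$ for the union of $\Omega$ and the disks $\ins(F)$ of all cycles $F$ contained in $\Omega$. Two faces are \emph{far apart} if no set $\ins(\Omega)$ contains both of their radial vertices. A vertex set $X$ is \emph{free} if no $(\Gamma_1,\Gamma_2)\in\cT$ of order less than $|X|$ has $X\subseteq V(\Gamma_1)$.

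\begin{theorem}[{Robertson and Seymour~\cite[(3.2)]{RS12}}]\label{thm:link}
For all $g$ and $q$ there is $\theta\ge3$ with the following property. Let $\Gamma$ be cellularly embedded with genus at most $g$ and have a respectful tangle of order $\theta$. In the closures of $q$ pairwise far apart faces, choose disjoint closed disks, one for each face, each meeting $\Gamma$ in a free set of at most two vertices. If a forest drawn in the surface meets the disks exactly in these vertices, then some forest in $\Gamma$ contains these vertices and induces the same partition of them into components.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:shield}]
We use induction on $g$. Let $q$ be the total number of vertices and edges of the $t\times t$ grid. Take $\theta$ from Theorem~\ref{thm:link} and let $c\ge\max\{q,3\theta\}$. Let $\cT$ be the tangle of order $\theta$ that points to heavy components.

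\smallskip\noindent\emph{Case 1: $\cT$ is not respectful.} Then some simple closed curve meets $\Gamma$ in a set $Y$ of fewer than $\theta$ vertices and bounds no disk that avoids the heavy component $\Gamma'$ of $\Gamma-Y$. Cutting along this curve shows that $\Gamma'$ has genus less than $g$ after capping. In particular, this case does not occur for $g=0$.

Every face of $\Gamma'$ that is not a face of $\Gamma$ contains a vertex of $Y$. By (S1), $\Gamma'$ has at most $\theta+g$ new facial walks. Each vertex on such a walk has a neighbour in $Y$, since $\Gamma'$ is an induced subgraph of a triangulation. Cap each new walk and join it to a new vertex of weight zero. This gives a triangulation $\Gamma''$ of smaller genus, in which deleting at most $c-\theta$ vertices leaves a heavy component. It has no $(R\cap V(\Gamma'))$-rooted grid minor of side $t(\theta+g+1)$, because some $t\times t$ subgrid would avoid the new vertices.

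Let $c''$ be the constant given by induction, and take $c\ge c''+\theta$. We obtain a shielding set $Z''$ and sets $Y''_\gamma$ for $\Gamma''$. Put $Z:=(Z''\cap V(\Gamma))\cup Y$. Put $Y_\gamma:=(Y''_\gamma\cap V(\Gamma))\cup Y$ for $\gamma\in R\cap V(\Gamma')$, and $Y_\gamma:=Y$ for the other $\gamma\in R$. A vertex of $\Gamma'$ within distance $c''$ of $Z''$ in $\Gamma''$ is within distance $c''$ of $Z$ in $\Gamma$. The heavy component of $\Gamma-Y_\gamma$ lies in $\Gamma'$, and in the heavy component of $\Gamma''-Y''_\gamma$ if $\gamma\in V(\Gamma')$. So $Z$ is as required.

\smallskip\noindent\emph{Case 2: $\cT$ is respectful.} Choose an incident face $f_\gamma$ for each $\gamma\in R$. Among these faces, take a maximal family $f_1,\dots,f_k$ of pairwise far apart ones. They have no common vertices, since $\theta\ge3$.

Suppose that $k\ge q$, and assign distinct faces of the family to the vertices and edges of the grid. In the face of a grid vertex take a disk touching one vertex of $R$. In the face of a grid edge take a disk touching two adjacent vertices. These sets are free because triangulations are $2$-connected. As the grid is planar, we can draw disjoint trees in the surface, one for each grid vertex, joining its vertex of $R$ to one vertex on the disk of each incident grid edge. Theorem~\ref{thm:link} now gives an $R$-rooted $t\times t$ grid minor. Hence $k<q$.

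For each $i$, choose a short walk $\Omega_i$ with $f_i\in\ins(\Omega_i)$ such that $\ins(\Omega_i)$ is inclusion-wise maximal. Let $Z$ contain one vertex of $\Gamma$ from each $\Omega_i$. Given $\gamma\in R$, there are $i$ and a short walk $\Omega$ with $f_i,f_\gamma\in\ins(\Omega)$. We may assume that $\Omega$ meets $\Omega_i$. Indeed, suppose that they are disjoint. If neither walk met the set $\ins(\cdot)$ of the other, then $\ins(\Omega)\cap\ins(\Omega_i)$ would be a nonempty proper subset of the surface that is both open and closed. So one walk lies in the interior of a disk $\ins(F)$ of the other. The disks of its cycles lie there too, since two disks that $\cT$ points away from cannot cover the surface. By maximality the inner walk is $\Omega$, and we may replace it by $\Omega_i$.

Let $Y_\gamma$ consist of the vertices of the faces on $\Omega$. It has at most $3\theta$ vertices, all within distance $2\theta$ of $Z$. If $\gamma\notin Y_\gamma$, then $f_\gamma$ is not on $\Omega$. Thus $f_\gamma$ and $\gamma$ lie in $\ins(F)$ for a cycle $F$ of $\Omega$. The vertices of $\Gamma$ on $F$ belong to $Y_\gamma$, so the heavy component of $\Gamma-Y_\gamma$ avoids $\ins(F)$.
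\end{proof}

\section{The even-faced case}\label{sec:even}

Write $\xi(G):=\xc(\STAB(G))$. Balas' theorem on unions of polytopes~\cite{Balas} and Chv\'atal's theorem on clique cutsets~\cite{Chvatal} give
\begin{equation}\label{eq:basic}
\xi(G)\le2^{|A|}\bigl(\xi(G-A)+1\bigr)\quad\text{for }A\subseteq V(G),\qquad\qquad
\xi(G)\le\sum_{B\text{ block of }G}\xi(B),
\end{equation}
where isolated nodes count as blocks. In this section we bound $\xi(G)$ for the following graphs.

\begin{definition}\label{def:even}
An \emph{even-faced structure of complexity $c$} is a decomposition $G=G_1\cup G_2$ into edge-disjoint subgraphs with the following properties.
\begin{enumerate}[(i)]
\item $G_1$ is an edge-disjoint union of connected bipartite graphs, called flaps. Some nodes are called pins. Each flap has two or three pins, and distinct flaps meet only in pins. The incidence graph $K$ of flaps and pins is connected and cellularly embedded with genus at most $c$.
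\item The common nodes $w_1,\dots,w_m$ of $G_1$ and $G_2$, called \emph{ports}, are pins of degree one in $K$. They lie on at most $c$ faces, called \emph{holes}, and are numbered hole by hole in their order along the facial walks. All other faces of $K$ are even.
\item $G_2$ has a path decomposition $X_1,\dots,X_m$ of adhesion at most $c$ with $w_i\in X_i$.
\end{enumerate}
The \emph{interior} of the bag $X_i$ is $X_i^\circ:=X_i\setminus(\{w_i\}\cup X_{i-1}\cup X_{i+1})$, where $X_0=X_{m+1}=\emptyset$.
\end{definition}

\begin{theorem}\label{thm:even}
For every $c$ there is $C$ such that every $n$-node graph $G$ with an even-faced structure of complexity $c$ satisfies
\[
\xi(G)\le C\Bigl(n^C+\sum_{i=1}^m\xi(G[X_i^\circ])\Bigr).
\]
The formulation can be computed in polynomial time from the structure and from formulations for the graphs $G[X_i^\circ]$, each of which is copied a bounded number of times.
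\end{theorem}

Let $\sigma(x):=\one-Mx$ and $P(G):=\conv\{x\in\Z^{V(G)}\mid Mx\le\one\}$. We rely on the following identity.

\begin{lemma}[\cite{CFHJW,CFHW}]\label{lem:PG}
Every graph $G$ satisfies $\STAB(G)=P(G)\cap[0,1]^{V(G)}$.
\end{lemma}

The \emph{class} $[y]$ of a vector $y\in\Z^{E(G)}$ is its image in $\Z^{E(G)}/M\Z^{V(G)}$. Suppose that $G$ is the union of edge-disjoint subgraphs $W_1,\dots,W_p$, called \emph{pieces}. For $I\subseteq[p]$, let $y_I$ agree with $y$ on the edges of the pieces in $I$ and be zero elsewhere. A \emph{hierarchy} on a finite set is the family of all sets that arise when it is recursively split into two nonempty parts until only singletons remain.

\begin{lemma}\label{lem:classes}
Suppose that each piece shares at most $b$ nodes with the other pieces. Let $\cC$ be a finite set of classes. Suppose that for every stable set $S$, with $y:=\sigma(\chi^S)$, there is a hierarchy on $[p]$ all of whose members $I$ satisfy $[y_I]\in\cC$. Then
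\[
\xi(G)\le2|V(G)|+p^2|\cC|^2+2^b\sum_{i=1}^p\bigl(\xi(W_i)+1\bigr).
\]
\end{lemma}

\begin{proof}
Fix a piece $W_i$ and a stable subset $T$ of its shared nodes. Consider the slack vectors of the stable sets of $W_i$ that meet the shared nodes exactly in $T$, extended by zero to $E(G)$. They all have the same class, since the edges at an unshared node all lie in $W_i$. Call their convex hull an \emph{initial polytope} of that class. It is an affine image of a face of $\STAB(W_i)$.

For $\lambda\in\cC$, let $Q(\lambda,1)$ be the convex hull of the union of the initial polytopes of class $\lambda$. For $2\le k\le p$ let
\[
Q(\lambda,k):=\conv\bigcup\bigl(Q(\mu,j)+Q(\lambda-\mu,k-j)\bigr),
\]
where the union is over $1\le j<k$ and $\mu$ with $\mu,\lambda-\mu\in\cC$. We call the members of these unions \emph{terms}, also for $k=1$, and discard everything that is empty. By induction, $Q(\lambda,k)$ is the convex hull of some nonnegative integer vectors of class $\lambda$. Hence $Q:=Q([\one],p)$ is contained in $\sigma(P(G))$. Induction along a hierarchy gives $y_I\in Q([y_I],|I|)$, so $Q$ contains $\sigma(\STAB(G))$. The kernel of $M$ is spanned by integer vectors, so $P(G)+\ker M=P(G)$. Lemma~\ref{lem:PG} therefore yields
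\[
\STAB(G)=\{x\in[0,1]^{V(G)}\mid\sigma(x)\in Q\}.
\]

To describe $Q$, introduce a nonnegative multiplier for each term. The multipliers of the terms of $Q$ must sum to $1$. For every other $Q(\lambda,k)$, the multipliers of its terms must sum to the total multiplier of the terms in which it occurs as a summand, counted with multiplicity. For each initial polytope $P$ with multiplier $\tau_P$, introduce a vector $z_P\in\tau_PP$. By homogenization this takes $\xc(P)$ inequalities. Then $Q$ is the set of all sums $\sum_Pz_P$. To see this, expand the polytopes $Q(\lambda,k)$ in order of decreasing $k$. Each step uses two identities for nonempty convex sets and nonnegative scalars: $\tau A+\tau'A=(\tau+\tau')A$, and $\tau\conv\bigcup_iA_i$ is the union of the sets $\sum_i\tau_iA_i$ with $\sum_i\tau_i=\tau$. Counting inequalities gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
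Assign each edge of $G_2$ to one bag containing it. The pieces are the flaps and the bags, so $p=O(n^2)$, and each piece has a bounded number of shared nodes. Flaps are bipartite, and by~\eqref{eq:basic} the $i$th bag has a formulation of size $O(\xi(G[X_i^\circ])+1)$. By Lemma~\ref{lem:classes}, it suffices to list a suitable set $\cC$ of polynomial size. All implicit constants depend only on $c$.

\smallskip\noindent\emph{Regions.} The ports cut the facial walks of the holes into \emph{segments}. The segment $s_i$ runs from $w_i$ to the next port $w_{i^+}$ on the same hole. A \emph{region} is a segment, or the facial walk of a face that is not a hole, started at a pin. A region $s$ is a sequence of \emph{corners} $(u,W,v)$, where $W$ is a flap and $u,v$ are pins. Replacing each corner by a fixed $u$--$v$ path in $W$ gives a walk $v_0,\dots,v_L$ in $G_1$. Define
\[
\omega_s(y):=\sum_{j=1}^L(-1)^jy(v_{j-1}v_j).
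\]
Then $\omega_s(Mz)=(-1)^Lz(v_L)-z(v_0)$. This vanishes for an even face. For a segment it depends only on the values of $z$ at the two ports.

\smallskip\noindent\emph{Strands.} Fix a stable set $S$, and let $x:=\chi^S$ and $y:=\sigma(x)$. Along a region put $\psi_j:=(-1)^j(x(v_j)-\frac12)\in\{\pm\frac12\}$. Then $(-1)^jy(v_{j-1}v_j)=\psi_{j-1}-\psi_j$. So each corner contributes $0$ or $\pm1$ to $\omega_s(y)$, and the nonzero contributions alternate in sign. Call a corner \emph{broken} if its contribution is nonzero. This happens exactly when $x(u)+x(v)$ and the length of its path have different parities. Since flaps are bipartite and have at most three corners, each flap has zero or two broken corners.

In each region, pair the first broken corner with the second, the third with the fourth, and so on. The contributions of a pair cancel. In an even face all broken corners are paired, because $\psi_L=\psi_0$. In a segment at most one is left unpaired. The pairs link the flaps with broken corners into paths and cycles, which we call \emph{open} and \emph{closed strands}. An open strand joins the unpaired corners of two segments.

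\smallskip\noindent\emph{The hierarchy.} Let $J_S$ be the multigraph on $[m]$ with the edges $ii^+$ and with an edge $ij$ for each open strand from $s_i$ to $s_j$. It has maximum degree at most three. It embeds in the surface of $K$: draw the cycle formed by the edges $ii^+$ inside each hole, and let each strand pass through its flap vertices and follow the face boundary between paired corners. No crossings arise, since no broken corner lies between two paired ones. Inside each of the at most $c$ cycles we can add a vertex adjacent to the whole cycle. Then every component has bounded diameter, so $J_S$ has bounded treewidth by (S2). Take a binary tree decomposition of bounded width in which each $i\in[m]$ has its own leaf, with $i$ in the bag of that leaf. As the degrees are bounded, it defines a hierarchy on $[m]$ in which $O(1)$ edges of $J_S$ leave each member.

We build a hierarchy on the pieces from the bottom up. First, assemble each strand by adding its flaps one at a time, in order. Second, merge each open strand from $s_i$ to $s_j$, where $i<j$, with the bag $X_i$. Third, merge the $m$ sets containing a bag according to the hierarchy on $[m]$. Finally, add the closed strands and the remaining flaps one at a time.

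\smallskip\noindent\emph{The data of a partial sum.} Let $I$ be a member of this hierarchy, and let $J\subseteq[m]$ index its bags. Then $J$ is a union of $O(1)$ intervals. Let $\partial J$ be the set of nodes lying both in a bag indexed by $J$ and in another bag, so that $|\partial J|=O(1)$. Let $U:=\bigcup_{i\in J}X_i\setminus\partial J$, and let $x^U$ agree with $x$ on $U$ and be zero elsewhere. The vector
\[
\hat y:=y_I+Mx^U
\]
has the same class as $y_I$. Its restriction to $G_2$ is determined by $J$ and $S\cap\partial J$.

Call a region \emph{regular} if, for each of its pairs of corners, $I$ contains both flaps or neither. For a segment $s_i$ we require in addition that one of the following holds:
\begin{enumerate}[(a)]
\item $w_i,w_{i^+}\in U$, and the flap of the unpaired corner, if there is one, is in $I$;
\item $w_i,w_{i^+}\notin U$, and the flap of the unpaired corner, if there is one, is not in $I$.
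\end{enumerate}
All but $O(1)$ regions are regular. This is clear if $I$ is a single piece or a consecutive part of a strand. Otherwise $I$ splits no strand, and $s_i$ can be irregular only if an edge of $J_S$ at $i$ has exactly one end in $J$, or a port of $s_i$ lies in $\partial J$.

For a regular segment of type (a) we have $\omega_s(\hat y)=\omega_s(y+Mx)=\omega_s(\one)$. For every other regular region we have $\omega_s(\hat y)=0$. The type of a regular segment is determined by $J$. For an irregular region, $\omega_s(\hat y)$ is an integer of absolute value $O(p)$. Consequently, over all $S$ and $I$, the \emph{data}
\[
\hat y|_{E(G_2)}\qquad\text{and}\qquad\bigl(\omega_s(\hat y)\bigr)_{s\text{ region}}
\]
range over a set of polynomial size that can be listed.

\smallskip\noindent\emph{Recovering the class.} We finish with a tree--cotree argument, cf.~\cite{Epp03}. Let $M_W$ be the incidence matrix of a flap $W$. For an integer labelling $\varphi$ of $E(K)$, let $y^\varphi$ be zero on $G_2$ and equal to $M_Wz^W$ on each flap $W$, where $z^W(u):=\varphi(Wu)$ for the pins $u$ of $W$ and $z^W:=0$ elsewhere. Call two vectors \emph{equivalent} if they differ by $Mz$ for an integer vector $z$ supported on $V(G_1)\setminus\{w_1,\dots,w_m\}$. Equivalent vectors have the same class and the same data.

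On a flap $W$ with colour class $W^+$ we have $\one=M_W\chi^{W^+}$. So $\hat y$ restricted to $W$ equals $M_Wz$ for an integer vector $z$ with entries in $[-2,2]$. Hence $\hat y$ is equivalent to $\hat y|_{E(G_2)}+y^\varphi$ for some $\varphi$ with $|\varphi|\le2$. Two moves on $\varphi$ preserve equivalence: adding an integer to all labels at a pin that is not a port, and adding an integer multiple of the $\pm1$-colouring of a flap to the labels at that flap. Fix a rooted spanning tree $T$ of $K-\{w_1,\dots,w_m\}$. Applying one move at each non-root vertex, from the root downwards, we reach $\varphi=0$ on $T$ and $|\varphi|=O(p)$ everywhere.

Each edge of $K$ is traversed exactly twice by the regions, and $\omega_s(y^\varphi)$ is a sum of the labels traversed by $s$ with fixed signs $\pm1$. Form a multigraph on the regions, in which each edge of $E(K)\setminus E(T)$ joins the two regions traversing it. It is connected, because the dual edges outside a spanning tree connect all faces, and the edges at the ports connect the segments of each hole. Let $T^*$ be a spanning tree of it. If $K$ has genus $g$, $f$ faces and $h$ holes, the number of edges outside $T\cup T^*$ is
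\[
|E(K)|-(|V(K)|-m-1)-(f-h+m-1)=g+h\le2c.
\]
Given the labels on these edges and the numbers $\omega_s(\hat y)$, we recover the labels on $T^*$ by repeatedly removing a leaf. So the class of $y_I$ is determined by the data and by at most $2c$ integers of absolute value $O(p)$.

Running through all choices lists representatives of a set $\cC$ as required. Equality of classes is a system of linear Diophantine equations, so it can be tested in polynomial time.
\end{proof}

\section{The general case}\label{sec:general}

The last ingredient turns a near-embedding into an even-faced structure.

\begin{theorem}\label{thm:reduction}
There are $\theta$ and $c'$, depending only on $H$ and $a$, with the following property. For every admissible $\theta$-inseparable graph $B$, one can compute in polynomial time a graph $G'$ on $O(n^2)$ nodes, with an even-faced structure of complexity $c'$, such that
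\begin{itemize}
\item $\STAB(B)$ is a projection of a face of $\STAB(G')$, and
\item after at most two nodes are deleted from each, the interiors of the bags induce pairwise disjoint small subgraphs of $B$.
\end{itemize}
\end{theorem}

We postpone its proof to Section~\ref{sec:enlarge} and first deduce the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $a$ from Lemma~\ref{lem:start}, and take $\theta\ge3$ large enough for Lemma~\ref{lem:start} and Theorem~\ref{thm:reduction}. We claim that there is a constant $C=C(H)$ such that $G$ has subgraphs $G_1,\dots,G_q$, none of them large, with
\begin{equation}\label{eq:rec}
\sum_{i=1}^q|V(G_i)|\le3n\qquad\text{and}\qquad\xi(G)\le C\Bigl(n^C+\sum_{i=1}^q\xi(G_i)\Bigr).
\end{equation}
If $G$ is not $\theta$-inseparable, this follows from~\eqref{eq:basic}. Otherwise, take $A$ from Lemma~\ref{lem:start} and use~\eqref{eq:basic} to pass to the blocks of $G-A$. They have at most $2n$ nodes in total, and at most one of them, say $B$, is large. We put the others among the $G_i$. If $B$ is bipartite, then $\xi(B)=O(n^2)$. If $B$ is not $\theta$-inseparable, we apply~\eqref{eq:basic} once more and pass to the components left by the separator. In the remaining case Lemma~\ref{lem:start}(ii) holds, so $B$ is admissible, and Theorems~\ref{thm:reduction} and~\ref{thm:even} together with~\eqref{eq:basic} give~\eqref{eq:rec}.

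We now show $\xi(G)\le2n^d$ by induction on $n$. This is clear for $n=1$. The graphs $G_i$ also exclude $H$ as an odd minor. So for $n\ge2$,
\[
\xi(G)\le Cn^C+2C\,(2n/3)^{d-1}\cdot3n\le2n^d,
\]
provided that $d$ is large enough in terms of $C$.

It remains to make the decomposition algorithmic. Inseparability and outcome (i) of Lemma~\ref{lem:start} are tested by trying all node sets of bounded size. If (i) fails, the tangle $\cT$ in that lemma controls no $K_t$ minor. We then use the algorithmic form of Theorem~\ref{thm:RS}, see~\cite{GSW} and also~\cite{KTW}: for suitable constants, $A$ and the near-embedding can be computed in polynomial time from a wall of sufficiently large constant size whose tangle agrees with $\cT$ on separations of order less than $\theta_0$. Such a wall exists if $\theta$ is large enough~\cite[(2.3)]{RST}. For a wall much larger than $\theta_0$, agreement means that, after deleting any set of fewer than $\theta_0$ nodes, most branch nodes lie in the large component. So we can find the wall by trying all choices of branch nodes, testing this condition, and linking them with the disjoint paths algorithm~\cite{RS13}.

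In each step, every recursively constructed formulation is copied a bounded number of times. Hence the encoding length and the running time satisfy recurrences of the same form as~\eqref{eq:rec}, and are polynomial.
\end{proof}

\section{Enlarging the vortices}\label{sec:enlarge}

We now prove Theorem~\ref{thm:reduction}. Let $B$ be admissible and $\theta$-inseparable, where $\theta$ will be chosen last. Let $c$ and the shielding set $Z$ be given by Theorem~\ref{thm:structure}. Add to $Z$ all hubs and one arbitrary vertex of $\Gamma_0$, and put $r:=c+2$. Distances are measured in $\Gamma$.

Let $N$ consist of the hubs, the bags, and the pins within distance $r$ of $Z$. This set is nonempty and contains all pins of vortices. A component of $\Gamma_0-N$ is either a single flap or contains a pin. In the latter case we call it a \emph{district}. All vertices of a district $D$ have distance at least $r$ from $Z$. Therefore
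\begin{equation}\label{eq:near}
\text{every pin in $N$ is joined to $Z$ by a path of length at most $r$ in $\Gamma-D$.}
\end{equation}
We will keep one district on the surface and turn everything else into a vortex.

\subsection{The outside of a district}

Fix a district $D$. Each edge of $\Gamma_0$ leaving $D$ joins a flap in $D$ to a pin in $N$. Denote these edges by $e_1,\dots,e_m$ and their pins by $u_1,\dots,u_m$; the pins need not be distinct. Let $K$ consist of $D$ and a short initial part of each $e_i$, ending in a new leaf $w_i$. A facial walk of $K$ that contains no $w_i$ is a facial walk of $\Gamma_0$. By~\eqref{eq:near}, a face of $K$ incident with some $w_i$ contains a vertex of $Z$. So by (S1), at most $h:=|Z|+a$ facial walks contain such leaves. We number the leaves walk by walk, in their order along the walks.

Let $B'$ be obtained from $B$ by deleting the edges of the flaps in $D$, and all nodes of these flaps other than $u_1,\dots,u_m$.

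\begin{lemma}\label{lem:outside}
There is $\rho$, depending only on $a$ and $c$, such that $B'$ has a path decomposition $X_1,\dots,X_m$ of adhesion at most $\rho$ with $u_i\in X_i$.
\end{lemma}

\begin{proof}
Fix $i<m$. We first bound the number $k$ of disjoint paths in $\Gamma_0-D$ from $\{u_1,\dots,u_i\}$ to $\{u_{i+1},\dots,u_m\}$, allowing paths of length zero. Take a thin neighbourhood of $D$ that avoids $\Gamma-D$ and whose boundary passes through the points $w_j$. These points are covered by at most $h+1$ disjoint arcs of the boundary, each containing only indices $j\le i$ or only indices $j>i$. Extend the paths along the edges $e_j$ to the arcs. Then $k'\ge k/(h+1)^2$ of them join the same two arcs.

Contract each of these two arcs to a point. We obtain an embedded graph $\Theta$ with two vertices and $k'$ parallel edges. If $\ell(f)$ and $\chi(f)$ are the boundary length and the Euler characteristic of a face $f$ of $\Theta$, then Euler's formula gives
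\[
\sum_f\bigl(\ell(f)/2-\chi(f)\bigr)\le a.
\]
A summand is zero if $f$ is a \emph{digon}, that is, a disk bounded by two edges, and is at least $\ell(f)/4$ otherwise. Call an edge of $\Theta$ \emph{exceptional} if it contains a vertex of $Z$, or borders a face that contains a vertex of $Z$, or borders a face that is not a digon. There are at most $4a+2|Z|$ exceptional edges. Following a path given by~\eqref{eq:near}, we get from any edge of $\Theta$ to an exceptional one by crossing at most $r$ digons. Each edge borders at most two digons, so $k'\le(2r+1)(4a+2|Z|)$.

By Menger's theorem, a set $Y$ of bounded size meets all paths of $\Gamma_0-D$ between the two sets of pins. A path $P$ of $B'$ between them has a trace in $\Gamma_0-D$, since for a node $v$ of $B'$ the vertices of $D$ in $\Gamma_v$ are leaves of $\Gamma_v$. For every vertex $\gamma$ of this trace, $P$ meets $\partial\gamma$. Hence $\partial Y$ meets $P$. We let $\rho$ be the resulting bound on $|\partial Y|$.

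The rest is the uncrossing argument behind~\cite[(8.1)]{RS9}. For each $i<m$ choose a separation of $B'$, with node sets $(L_i,R_i)$, such that $u_1,\dots,u_i\in L_i$ and $u_{i+1},\dots,u_m\in R_i$. Choose it to minimize first $|L_i\cap R_i|$ and then $|L_i|-|R_i|$. The pairs $(L_i\cap L_{i+1},R_i\cup R_{i+1})$ and $(L_i\cup L_{i+1},R_i\cap R_{i+1})$ are candidates for $i$ and $i+1$, with the same total order. So the first one equals $(L_i,R_i)$, that is, $L_i\subseteq L_{i+1}$ and $R_i\supseteq R_{i+1}$. With $L_m:=R_0:=V(B')$, the bags $X_i:=L_i\cap R_{i-1}$ are as required.
\end{proof}

\subsection{Choosing the district}

Put $\kappa:=\max\{(2a+1)c,\,2\rho+1\}$. Call a set of vertices of $\Gamma$ \emph{avoidable} if there is a set $Y$ of at most $\kappa$ nodes such that the large component of $B-Y$ misses $B_\gamma$ for all $\gamma$ in the set. Single vertices are avoidable by Lemma~\ref{lem:transfer}.

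\begin{lemma}\label{lem:district}
If $\theta$ is large enough in terms of $a$ and $c$, then some district $D$ is not avoidable. No vertex of $R$ belongs to such a district or is adjacent to it in $\Gamma$.
\end{lemma}

\begin{proof}
Contract every district of $\Gamma$ to a vertex. In the resulting connected graph all vertices are within distance $r+2$ of $Z$. By (S2) it has a tree decomposition whose bags have size at most some $k=k(a,c)$. Let $\theta\ge k\kappa$. For a large connected subgraph $L$ of $B$, the bags that meet the image of $\bigcup_{v\in V(L)}\Gamma_v$ form a subtree. Any two large subgraphs intersect, so by the Helly property one bag belongs to all these subtrees.

Suppose that all districts are avoidable. Then each vertex of this bag represents an avoidable set. Delete from $B$ the union of the at most $k$ corresponding sets $Y$. The remaining large component is contained in the large component of each $B-Y$. So its subtree misses the bag, a contradiction.

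Now let $\gamma\in R$ belong to a district $D$ or be adjacent to it. The connected set $V(D)\cup\{\gamma\}$ has distance at least $r-1>c$ from $Z$, so it avoids $Y_\gamma$. Like $\gamma$, it therefore lies outside the heavy component of $\Gamma-Y_\gamma$. By Lemma~\ref{lem:transfer}, the set $\partial Y_\gamma$ shows that $D$ is avoidable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $D$ be a district that is not avoidable. Let $G_1$ be the union of its flaps, where for each $i$ the pin $u_i$ is replaced, in the flap incident with $e_i$, by a new node $w_i$. The incidence graph of $G_1$ is $K$, and we cap its facial walks. By Lemma~\ref{lem:district}, all flaps of $G_1$ are bipartite and all faces of $K$ without a port are even.

Obtain $G_2$ from $B'$ by adding, for each $i$, a path $u_iw_i'w_i$ with a new middle node $w_i'$. With $X_i$ from Lemma~\ref{lem:outside}, the bags $X_i\cup\{w_i',w_i\}$ complete an even-faced structure of $G':=G_1\cup G_2$, of complexity $c':=\max\{h,\rho\}$. On the face of $\STAB(G')$ where the constraints of all edges $u_iw_i'$ and $w_i'w_i$ are tight, we have $x(w_i)=x(u_i)$. This face projects onto $\STAB(B)$.

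Let $Y_i:=\{u_i\}\cup(X_i\cap(X_{i-1}\cup X_{i+1}))$, so that $|Y_i|\le\kappa$. Deleting $u_i$ and $w_i'$ from the interior of the $i$th bag leaves $X_i\setminus Y_i$. This set contains no $u_j$, because $u_j\in X_j$. So it is a union of components of $B-Y_i$ and misses $B_\gamma$ for all $\gamma\in V(D)$. Since $D$ is not avoidable, the large component of $B-Y_i$ is not among them. Hence $X_i\setminus Y_i$ is small. These sets are pairwise disjoint.

Finally, $Z$, $D$ and the separations in Lemma~\ref{lem:outside} can all be found by trying all sets of bounded size.
\end{proof}

\section{Graphs without two disjoint odd cycles}\label{sec:ocp1}

\begin{proof}[Proof of Proposition~\ref{prop:ocp1}]
By~\eqref{eq:basic}, we may assume that $G$ is $2$-connected and cannot be made bipartite by deleting three nodes. It is shown in~\cite[Section~4]{CFHW} that then $\xi(G)\le\xi(G')+O(n+|E(G)|)$, where $G'$ has $O(n)$ nodes and is embedded in the projective plane with every face bounded by an even cycle. We may assume that $G'$ is not bipartite.

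In~\cite[Section~3]{CFHW}, $\sigma(P(G'))$ is written as the convex hull of polyhedra $P_v$, one for each vertex $v$ of the dual graph. Each $P_v$ has an extended formulation of size $O(n)$ and the same recession cone as $\sigma(P(G'))$. Moreover, every extreme point of $\sigma(P(G'))$ is the characteristic vector of a dual cycle that crosses a fixed odd cycle of $G'$ an odd number of times, and it belongs to $P_v$ for every $v$ on that dual cycle.

Such dual cycles are non-contractible, so any two of them intersect. By the Helly property, every tree decomposition of the dual graph has a bag meeting all of them. The dual graph has treewidth $O(\sqrt n)$~\cite{AST}. So $O(\sqrt n)$ of the polyhedra $P_v$ suffice. Balas' theorem and Lemma~\ref{lem:PG} give $\xi(G')=O(n^{3/2})$.
\end{proof}

\end{document}
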